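\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\N{{\mathcal N}}
\def\T{{\mathcal T}}
\def\HH{{\mathcal H}}
\def\A{{\mathbb A}}
\def\cee{{\mathbb C}}
\def\que{{\mathbb Q}}
\def\real{{\mathbb R}}
\def\zed{{\mathbb Z}}
\def\rk{\operatorname{rk}}
\def\Tr{\operatorname{Tr}}
\def\dist{\operatorname{dist}}
\def\covol{\operatorname{covol}}

\begin{document}

\title[On Siegel's lemma for quadratic forms]{On Siegel's lemma for quadratic forms over totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally imaginary number field. We prove that any $R$ quadratic forms over $K$ of height at most $B$, in $N \gg R(\log N)^2$ variables, have a nontrivial common zero of height $\ll B^{O(R(\log N)^2/N)}$. No regularity is assumed, and the exponent is optimal up to the logarithmic factor. In particular, the best exponent in Cassels' theorem over $K$ is $N^{-1+o(1)}$, whereas over a field with a real place it is at least $1/2$. For totally isotropic subspaces of dimension $m$ we show that the best exponent is asymptotic to $Rm^2/2N$ in a wide range of $m$. These results follow from an analogue of the Chevalley--Warning theorem for lattice points in a ball.
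\end{abstract}

\maketitle

\section{Introduction and notation}

Let $K$ be a number field, $Z \subseteq K^N$ a subspace of dimension $L$, and $F$ a nonzero quadratic form on $K^N$. Cassels \cite{cassels} showed that an isotropic form over $\que$ has a nontrivial zero of height $\ll H(F)^{(N-1)/2}$, and an example of Kneser shows that this exponent is sharp. Raghavan \cite{raghavan} obtained the same bound over number fields. More can be said when the Witt index is large, by the following theorem of Vaaler, which is due to Schlickewei \cite{schlickewei} over $\que$.

\begin{thm}[\cite{vaaler}] \label{vaaler_thm} Suppose that the maximal totally isotropic subspaces of $(Z,F)$ have dimension $M \geq 1$. Then one of them, say $W$, satisfies
$$H(W) \ll_{K,N} H(F)^{\frac{L-M}{2}} H(Z).$$
\end{thm}

This is the basis of Fukshansky's effective Witt decomposition \cite{witt}, and of much of the theory of search bounds surveyed in \cite{survey}. Together with Siegel's lemma \cite{bv} it produces a zero with exponent $(L-M)/2M$ on $H(F)$. For a regular space this exponent is at least $1/2$. If $K$ has a real place, no number of variables permits a smaller exponent (see section~7).

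Linear equations behave differently. By Siegel's lemma, $R$ of them in $N$ variables can be solved with exponent $R/(N-R)$. Over $\mathbb F_q(t)$ quadratic equations follow the linear pattern: Tsen and Lang's use of the Chevalley--Warning theorem (see \cite{lang}, \cite{sw}) gives the exponent $2R/(N-4R)$. The purpose of this paper is to prove that the same is true, up to logarithms, over every number field without real places.

The closest earlier result is qualitative. Schmidt \cite{schmidt_odd} proved that rational forms of odd degree have zeros with an arbitrarily small exponent once the number of variables is sufficiently large, and Wang \cite{wang} extended his method to forms of any degree over totally imaginary fields. That method proceeds by repeated diagonalization and does not determine the rate at which the exponent decreases. The circle method for systems of quadratic forms, as developed by Rydin Myerson \cite{myerson} and by Kim and Yeon \cite{ky}, needs few variables, but it treats a fixed nonsingular system in an expanding box. Here the system is arbitrary and the box is much smaller than the coefficients.
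\bigskip

We now fix notation. Unless stated otherwise, $K$ is totally imaginary of degree $d$, with ring of integers $O_K$. We identify $K_\real = K \otimes \real$ with $\cee^{d/2}$, and write $|a|$ for the largest modulus of a component of $a \in K_\real$. Heights are those of \cite{witt}. Thus $H(x)$ is the absolute projective height, with Euclidean norms at the infinite places, $H(F)$ is the height of the coefficient vector of $F$, and $H(Z)$ is the height of the Grassmann coordinates of $Z$. For a positive integer $n$ put
\begin{equation}
\label{kappa}
s(n) = 24 + 4 \lceil \log_2 dn \rceil, \qquad \kappa(n) = 256\, s(n)^2 + 4.
\end{equation}
Then $\kappa(n) \ll (\log dn)^2$ with an absolute constant. All implied constants in this paper are effective. Our first result is a quadratic Siegel's lemma.

\begin{thm} \label{siegel} Let $Z \subseteq K^N$ be a subspace of dimension $L$, let $F_1,\dots,F_R$ be nonzero quadratic forms on $K^N$, and put $\kappa = \kappa(L)$. If $L > 2\kappa R$, then the forms have a common zero $0 \neq x \in Z$ with
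$$H(x) \ll_{K,N} \Big\{ H(Z) \prod_{j=1}^R H(F_j)^{\kappa} \Big\}^{\frac{1}{L - 2\kappa R}}.$$
\end{thm}

The bound over $\mathbb F_q(t)$ is this same formula with $\kappa = 2$. The existence of a zero is part of the conclusion; for comparison, Leep's classical existence theorem \cite{leep} asks for about $2R^2$ variables. Theorem \ref{siegel} is the case $m=1$ of the following.

\begin{thm} \label{subspace} With the same notation, let $m \geq 1$ and suppose that
$$L' = L - 2\kappa R - (m-1)(2R+1) > 0.$$
Then there is a subspace $W \subseteq Z$ of dimension $m$ on which $F_1,\dots,F_R$ vanish, with
$$H(W) \ll_{K,N} \Big\{ H(Z) \prod_{j=1}^R H(F_j)^{\kappa + \frac{m-1}{2}} \Big\}^{\frac{m}{L'}}.$$
\end{thm}

Let $e_K(N,R,m)$ be the infimum of the $e$ such that, for all $B \geq 1$, any $R$ quadratic forms on $K^N$ of height at most $B$ vanish on an $m$-dimensional subspace of height $\ll_{K,N,e} B^e$.

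\begin{cor} \label{exponent} Let $\kappa = \kappa(N)$. Whenever the last denominator is positive,
$$\frac{Rm(m+1)}{2N} \leq e_K(N,R,m) \leq \frac{Rm(m-1+2\kappa)}{2\big(N - 2\kappa R - (m-1)(2R+1)\big)}.$$
In particular, for fixed $K$ and $R$ we have $e_K(N,R,1) = N^{-1+o(1)}$. For fixed $K$,
$$e_K(N,R,m) \sim \frac{Rm^2}{2N} \qquad \text{when } \ \frac{m}{(\log N)^2} \to \infty \ \text{ and } \ \frac{mR}{N} \to 0.$$
\end{cor}

We do not know whether $\kappa$ can be replaced by a constant depending only on $K$. The numbers in (\ref{kappa}) have not been optimized, and for small $N$ we do not improve on Theorem \ref{vaaler_thm}.

These statements come from a counting theorem. By a {\it lattice} we mean a finitely generated torsion-free $O_K$-module $\Lambda$ with a Euclidean norm on $\Lambda_\real = \Lambda \otimes_\zed \real$, such that the elements of $K_\real$ whose components all have modulus one act as isometries.

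\begin{thm} \label{warning} Let $\Lambda_0$ be a lattice of rank at most $n$ over $O_K$. Let $F_1,\dots,F_R$ be quadratic forms over $K$ such that $F_j(\Lambda_0) \subseteq O_K$ and $|F_j(x)| \leq B_j \|x\|^2$ on $(\Lambda_0)_\real$, where $B_j \geq 1$. Then
$$\frac{\# \{ x \in \Lambda_0 : \|x\| \leq 1,\ F_1(x) = \dots = F_R(x) = 0 \}}{\# \{ x \in \Lambda_0 : \|x\| \leq 1 \}} \gg_{K,n} (B_1 \cdots B_R)^{-d \kappa(n)}.$$
\end{thm}

The number of values available to $(F_1,\dots,F_R)$ on the ball is about $(B_1 \cdots B_R)^d$. Warning's second theorem \cite{warning} is the corresponding inequality over a finite field, with exponent $2$ in place of $\kappa(n)$.
\bigskip

The proof replaces the given system by an extremal one, to which the circle method applies. Section~2 collects facts on lattices. In section~3 we study an approximate rank and kernel of a real bilinear form. Section~4 contains the combinatorial lemma that bounds the number of forms of small rank. In section~5 we construct the extremal system and apply that lemma twice, for the minor arcs and for the singular series. Theorem \ref{warning} is proved in section~6, and the other results in section~7.

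\section{Lattices and spaces of forms}

In sections 2--6 we fix $n$ and put $\nu = dn$. We write $\rk$ for rank over $\zed$ and $\dim$ for dimension over $\que$. All ranks are bounded in terms of $\nu$, and implied constants depend only on $K$ and $n$.

Let $T$ be a lattice. By convexity, $a \in K_\real$ acts on $T_\real$ with norm at most $|a|$. Submodules and torsion-free quotients of $T$ are lattices. So is $T^* = \operatorname{Hom}_\zed(T,\zed)$, with the dual norm and the action $(ay)(x) = y(ax)$. Let $\lambda_i(T)$ be the successive minima of $T$ over $\zed$, and put
$$\chi(T) = -\log \covol(T), \qquad h^0(T) = \sum_i \max\{0, -\log \lambda_i(T)\}.$$
Both are zero for $T=0$. The standard count of lattice points, Minkowski's second theorem, and Mahler's transference theorem give
\begin{equation}
\label{count}
\#\{x \in T : \|x\| \leq t\} \asymp \prod_i \max\{1, t/\lambda_i(T)\} \qquad (t>0),
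\end{equation}
\begin{equation}
\label{RR}
h^0(T) - h^0(T^*) = \chi(T) + O(1).
\end{equation}
Thus a ball of fixed radius about the origin contains $\asymp e^{h^0(T)}$ points of $T$.

For $\tau \geq 0$, call $T$ {\it $\tau$-dense} if all $\lambda_i(T) \leq e^{-\tau}$, and call it {\it dense} if it is $0$-dense. If $T$ is $\tau$-dense, then $h^0(T) = \chi(T) + O(1)$, and nonzero vectors of $T^*$ have norm at least $e^\tau$.

Fix a $\zed$-basis $\omega_1,\dots,\omega_d$ of $O_K$ and a constant $0<c_0 \leq 1/2$ with $c_0 |\omega_i| \leq 1/2$ for all $i$. Let $T^{(\tau)}$ be the $O_K$-submodule of $T$ generated by the vectors of norm at most $c_0 e^{-\tau}$. It is generated over $\zed$ by vectors of norm at most $e^{-\tau}/2$, so it is $\tau$-dense.

\begin{lem} \label{trunc} We have $\chi(T^{(\tau)}) \geq h^0(T) - \tau (\rk T - \rk T^{(\tau)}) - O(1)$, and $\chi(T^{(0)}) = h^0(T) + O(1)$.
\end{lem}

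\proof
The minima not exceeding $c_0 e^{-\tau}$ are the same for $T$ and $T^{(\tau)}$. Each other minimum of $T$ contributes at most $\tau + O(1)$ to $h^0(T)$, and each other minimum of $T^{(\tau)}$ contributes at least $\tau$ to $h^0(T^{(\tau)})$. Finally, $h^0(T^{(0)}) \leq h^0(T)$.
\endproof

A {\it contraction} is an $O_K$-linear map $\pi : T \to T'$ of operator norm at most one. It is {\it admissible} if its kernel contains no nonzero vector of norm less than one. A composite of admissible maps is admissible. Each fibre of an admissible map has $O(1)$ points in the unit ball, and therefore $h^0(T) \leq h^0(T') + O(1)$.
\smallskip

A real bilinear form $b$ on $T_\real \times T'_\real$ is {\it balanced} if $b(ax,x') = b(x,ax')$ for all $a \in K_\real$. For a quadratic form $F$ over $K_\real$ on $T_\real$, put
$$q_F(x) = \Tr_{K_\real/\real} F(x), \qquad b_F(x,y) = q_F(x+y) - q_F(x) - q_F(y).$$
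By trace duality, $F \mapsto b_F$ is a bijection onto the balanced symmetric forms, and $F$ is defined over $K$ exactly when $b_F$ is rational on $T \times T$. Let $\|F\|$ be the Hilbert--Schmidt norm of $b_F$. Pull-back by a contraction does not increase it.

Let $\Gamma(T)$ be the module of quadratic forms that map $T$ into the inverse different of $K$. It is a lattice, since $(u^2F)(x) = F(ux)$. If $F \in \Gamma(T)$, then $q_F$ and $b_F$ are integral on $T$. Conversely, if $b_F$ is integral, then $2F \in \Gamma(T)$. For a $K$-vector space $\F$ of quadratic forms on $T \otimes \que$, define
$$w(T,\F) = \log \covol (\F \cap \Gamma(T)),$$
the covolume being taken in the real span $\F_\real$.

\begin{lem} \label{pull} Let $\Lambda$ be $\tau$-dense, $\F$ a space of forms on $\Lambda$, and $\pi : T \to \Lambda$ a contraction. Then nonzero elements of $\Gamma(\Lambda)$ have norm at least $e^{2\tau}$, and
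$$w(T,\pi^*\F) \leq w(\Lambda,\F) - 2\tau (\dim \F - \dim \pi^*\F) + O(1).$$
In particular, $w(\Lambda,\F) \geq 2\tau \dim \F - O(1)$.
\end{lem}

\proof
If $0 \neq F \in \Gamma(\Lambda)$, then $b_F$ takes a nonzero integer value on two vectors of norm at most $e^{-\tau}$. This proves the first claim. Let $A = \F \cap \Gamma(\Lambda)$, and let $A_0$ be the kernel of $\pi^*$ on $A$. By Minkowski's theorem $\covol(A_0) \gg e^{2\tau \rk A_0}$, while $\covol(A/A_0) \geq \covol(\pi^* A) \geq e^{w(T,\pi^*\F)}$. Multiplying gives the inequality. For the last claim take $T=0$.
\endproof

\section{Approximate rank of a bilinear form}

Let $T,T'$ be dense lattices and $b$ a balanced form on $T_\real \times T'_\real$. Write $bx$ for the functional $b(x,\cdot)$. Let $T_b$ be the lattice $T \oplus T'^*$ with the norm
$$\|(x,y)\|^2 = \|x\|^2 + \|bx - y\|^2,$$
and define the {\it rank} of $b$ by $r(b) = \chi(T) - h^0(T_b)$. Put
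$$\N_b(t) = \{ x \in T : \|x\| \leq t,\ \dist(bx,T'^*) \leq t \}.$$
The points of $T'^*$ are $1$-separated, so (\ref{count}) gives, for each fixed $t>0$,
\begin{equation}
\label{Nb}
|\N_b(t)| \asymp_t e^{\chi(T) - r(b)}.
\end{equation}
The lattice $T_b$ is familiar from Davenport's treatment of Weyl sums \cite{davenport}, and $r(b)$ is an archimedean version of the analytic rank of Gowers and Wolf \cite{gw}.

\begin{lem} \label{rank} The rank has the following properties.
\begin{enumerate}
\item[(a)] The transpose $b^t$ satisfies $r(b^t) = r(b) + O(1)$.
\item[(b)] Adding an integral form does not change $r(b)$, and adding a form of norm $O(1)$ changes it by $O(1)$.
\item[(c)] If $k$ and the integers $j_i$ are $O(1)$, then $r(\sum_{i=1}^k j_i b_i) \leq \sum_{i=1}^k r(b_i) + O(1)$.
\item[(d)] Pull-back in either variable by a contraction of dense lattices increases the rank by at most $O(1)$.
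\end{enumerate}
\end{lem}

\proof
The pairing
\begin{equation}
\label{pairing}
\big\langle (x,y),(x',y') \big\rangle = y'(x) - y(x') = (bx-y)(x') - (b^t x' - y')(x)
\end{equation}
identifies $T'_{b^t}$ isometrically with the dual of $T_b$. Since $\chi(T_b) = \chi(T) - \chi(T')$, (a) follows from (\ref{RR}). Part (b) follows from the definition and (\ref{Nb}).

If $X_1,X_2$ are nonempty finite subsets of $T$, then some element has at least $|X_1||X_2|/|X_1+X_2|$ representations $x_1+x_2$. Subtracting one of them from each gives
\begin{equation}
\label{sumset}
|(X_1-X_1) \cap (X_2-X_2)| \geq \frac{|X_1||X_2|}{|X_1+X_2|}.
\end{equation}
Take $X_i = \N_{b_i}(1)$. The set on the left lies in $\N_{b_1+b_2}(4)$, and $|X_1+X_2| \ll e^{\chi(T)}$. Hence $r(b_1+b_2) \leq r(b_1) + r(b_2) + O(1)$. Since also $\N_b(1) \subseteq \N_{jb}(|j|+1)$, we obtain (c). Pull-back in the second variable can only enlarge $\N_b(1)$, and with (a) this proves (d).
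\endproof

Now let $T'=T$ and let $b$ be symmetric. The {\it kernel} of $b$ is the dense lattice $T[b] = (T_b)^{(0)}$, together with the map $\pi : T[b] \to T$, $\pi(x,y) = x$. This map need not be injective.

\begin{lem} \label{kernel} The map $\pi$ is admissible, $\rk T[b] \leq \rk T$, and
$$\chi(T[b]) = \chi(T) - r(b) + O(1).$$
\end{lem}

\proof
A nonzero vector $(0,y)$ has norm at least one, so $\pi$ is admissible. The pairing (\ref{pairing}) is now a nondegenerate integral alternating form on $T_b$, bounded by the product of the norms. Since $T[b]$ is generated by vectors of norm at most $1/2$, the pairing vanishes on it. Thus $\rk T[b] \leq \frac12 \rk T_b = \rk T$. The formula for $\chi$ follows from Lemma \ref{trunc}.
\endproof

The next inequality replaces Flanders' argument \cite{flanders} for spaces of matrices of bounded rank. For the version of that argument over small finite fields, see Haramaty and Shpilka \cite{hs} and Lampert \cite{lampert}.

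\begin{lem} \label{halving} Let $b,b'$ be balanced symmetric forms on a dense lattice $T$, and let $\pi : T[b] \to T$ be as above. Then
$$2 r(\pi^* b') \leq r(b') + r(b+b') - r(b) + O(1).$$
\end{lem}

\proof
Consider the form $g(v,x) = b'(\pi v, x)$ on $T[b] \times T$, and let $\delta = r(g)$. By Lemma \ref{rank}(d), $r(\pi^* b') \leq \delta + O(1)$. Put $t = c_0/10$, $X_1 = \N_{b'}(t)$ and $X_2 = \N_{b+b'}(t)$.

For $x \in T$ and $v = (x',y') \in T[b]$ we have
$$b(\pi v,x) = y'(x) + (bx'-y')(x).$$
So the functional $v \mapsto b(\pi v,x)$ is within $\|x\|$ of $T[b]^*$. It follows that $g(\cdot,x)$ is within $2t$ of $T[b]^*$ when $x \in X_2$. It is within $t$ of $T[b]^*$ when $x \in X_1$. Hence $X_1+X_2 \subseteq \N_{g^t}(1)$, and $|X_1+X_2| \ll e^{\chi(T) - \delta}$ by Lemma \ref{rank}(a). By (\ref{sumset}), the set $X = \N_{b'}(2t) \cap \N_{b+b'}(2t)$ satisfies
$$|X| \gg e^{\chi(T) - r(b') - r(b+b') + \delta}.$$

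On the other hand, each $x \in X$ has $\|x\| \leq 2t$ and $\dist(bx,T^*) \leq 4t$. So $x = \pi v$ for some $v \in T[b]$ of norm at most $c_0$, and this $v$ lies in $\N_g(1)$. By Lemma \ref{kernel},
$$|X| \ll e^{\chi(T[b]) - \delta} \ll e^{\chi(T) - r(b) - \delta}.$$
Comparing the two estimates proves the lemma.
\endproof

\begin{lem} \label{major} There is a constant $c_1$ with the following property. Let $T$ be $\tau$-dense, and let $F \in \Gamma(T)_\real$ satisfy $r(b_F) \leq \eta$, where $0 \leq \eta \leq \tau - c_1$. Then there are a positive integer $t \ll e^\eta$ and $G \in t^{-1}\Gamma(T)$ with $\|F-G\| \ll e^\eta$.
\end{lem}

\proof
Put $b=b_F$. Suppose that $\pi(T[b])$ lies in a proper subspace $U$ of $T_\real$. Choose $z \in T \setminus U$ of norm at most $e^{-\tau}$. Translating by $jz$ for $0 \leq j \leq e^\tau$ shows that $T \cap U$ has $\ll e^{\chi(T) - \tau}$ points in the unit ball. By Lemma \ref{kernel} it has $\gg e^{\chi(T) - \eta}$ such points, which is a contradiction if $c_1$ is large.

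Thus $\pi(T[b])$ has finite index $t'$ in $T$, and $\pi$ is injective because $\rk T[b] \leq \rk T$. So $T[b]$ is the graph, over $\pi(T[b])$, of a $K$-linear map $a : T \otimes \que \to T^* \otimes \que$. As a bilinear form $a$ is balanced, and it is symmetric because (\ref{pairing}) vanishes on $T[b]$. Also $t'a$ is integral. Hence $a = b_G$ with $2t'G \in \Gamma(T)$. Computing in an orthonormal basis,
$$t' \det\big(1 + (b-a)^2\big)^{1/2} = e^{\chi(T) - \chi(T[b])} \ll e^\eta,$$
and we may take $t=2t'$.
\endproof

\section{Counting forms of small rank}

Let $s = s(n)$ be as in (\ref{kappa}), and put
$$D = 2^s, \qquad \theta = \frac{1}{128 s^2}, \qquad C = \frac{2}{\theta} = \kappa(n) - 4.$$
Since $2^{s/2} \geq s^2$ and $2^{s/2} \geq 2^{12} \nu^2$, we have
\begin{equation}
\label{Dtheta}
D\theta \geq 32 \nu^2.
\end{equation}

The following lemma says that if few forms of a family nearly vanish on any one large sublattice, then few forms of the family have small rank. It is similar in spirit to Karger's bound for the number of small cuts in a graph, and to its extension to linear codes by Khanna, Putterman and Sudan \cite{kps}. We state it abstractly because it will be used in two settings. In both, $c(T)$ is a logarithmic index of $T$, and $r_T$ is the rank of a form restricted to $T$.

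\begin{lem} \label{counting} Let $\rho>0$ and $E = \rho/D^3$. Let $\A$ be an abelian group, partitioned into at most $e^{D\theta\rho}$ cells. Let $\T$ be a set with a function $c : \T \to \real$ and an element $T_0$ such that $c(T_0)=0$. For each $T \in \T$ suppose given a function $r_T : \A \to \real$ and, for each $\sigma \in \A$, an element $T[\sigma] \in \T$ that depends only on $T$ and the cell of $\sigma$. Assume that for all $T$ and all elements of $\A$:
\begin{enumerate}
\item[(A1)] $r_T(\sum_{i=1}^k j_i \alpha_i) \leq \sum_{i=1}^k r_T(\alpha_i) + E$ if $1 \leq k \leq D$ and $0 \leq j_i \leq D^4$;
\item[(A2)] $c(T[\sigma]) \leq c(T) + r_T(\sigma) + E$;
\item[(A3)] $2 r_{T[\sigma]}(\beta) \leq r_T(\beta) + r_T(\sigma+\beta) - r_T(\sigma) + E$;
\item[(A4)] the set $\{\alpha : r_T(\alpha) \leq \rho/D\}$ meets at most $e^{\theta(c(T)+\rho)}$ cells.
\end{enumerate}
Then the set $\{\alpha : r_{T_0}(\alpha) \leq \rho\}$ meets at most $e^{\rho/4}$ cells.
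\end{lem}

\proof
Let $Y$ consist of one element of this set from each cell that it meets. Put
$$Y_T = \{\alpha \in Y : r_T(\alpha) \leq 2E\}, \qquad f(k) = \max \{ |Y_T| : c(T) \leq 3k\rho \}.$$
Let $\ell = 4s$, so that $2^\ell = D^4$.

We first place each tuple $(\alpha_1,\dots,\alpha_k) \in Y^k$, $k \leq D$, inside one of the sets $Y_T$. For $0 \leq j \leq \ell$, let $P_j$ be the set of integer combinations of the $\alpha_i$ with coefficients in $[0,2^{\ell-j}]$. For $j=1,\dots,\ell$ in turn, choose $\sigma_j \in P_j$ at which $r_{T_{j-1}}$ is largest, and put $T_j = T_{j-1}[\sigma_j]$. Let $u_j$ be the maximum of $r_{T_j}$ on $P_j$.

By (A1), $u_0 \leq k\rho + E$. If $\beta \in P_j$, then $\sigma_j + \beta \in P_{j-1}$ and $r_{T_{j-1}}(\beta) \leq r_{T_{j-1}}(\sigma_j)$. So (A3) gives $2u_j \leq u_{j-1} + E$, and hence
$$u_j \leq 2^{-j} k\rho + E.$$
In particular $u_\ell \leq 2E$, so all the $\alpha_i$ lie in $Y_{T_\ell}$. By (A2),
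$$c(T_\ell) \leq \sum_{j=1}^\ell (u_{j-1} + E) \leq 2k\rho + 2\ell E \leq 3k\rho.$$
Moreover, $T_\ell$ is determined by the cells of $\sigma_1,\dots,\sigma_\ell$.

Consequently, if $Y' \subseteq Y$, and if the combinations of $k$ elements of $Y'$ with coefficients in $[0,D^4]$ meet at most $Q$ cells altogether, then counting tuples gives
\begin{equation}
\label{tuples}
|Y'|^k \leq Q^\ell f(k)^k.
\end{equation}
With $Y'=Y$ and $k=D$ we obtain $|Y| \leq e^{\ell\theta\rho} f(D)$.

Next take $Y' = Y_T$, where $c(T) \leq 6k\rho$. By (A1) the combinations in question have $r_T \leq (2D+1)E \leq \rho/D$. By (A4) we may therefore take $Q = e^{7k\theta\rho}$, and (\ref{tuples}) gives $f(2k) \leq e^{7\ell\theta\rho} f(k)$. Finally, $f(1) \leq e^{4\theta\rho}$ by (A4). Since $D=2^s$,
$$|Y| \leq e^{(\ell + 7\ell s + 4)\theta\rho} \leq e^{32 s^2 \theta\rho} = e^{\rho/4}.$$
\endproof

\section{An extremal system}

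Let $\Lambda_0$, $F_j$ and $B_j$ be as in Theorem \ref{warning}, and put
\begin{equation}
\label{tau}
\tau = \tau_0 + \frac{d}{\nu} \log (B_1 \cdots B_R).
\end{equation}
Here $\tau_0$ is sufficiently large in terms of $K$ and $n$. Implied constants do not depend on $\tau_0$ until the last line of section~6.

A {\it model} $(T,\G)$ consists of a $\tau$-dense lattice $T$ with $\rk T \leq \nu$, an admissible map $T \to \Lambda_0$, and a $K$-vector space $\G$ of quadratic forms on $T$ containing the pull-backs of $F_1,\dots,F_R$. Define
$$\Phi(T,\G) = \chi(T) - 3\tau \rk T - C \big( w(T,\G) - \tau \dim \G \big).$$
By Lemma \ref{pull}, $w(T,\G) \geq -O(1)$ and
\begin{equation}
\label{Phi_up}
\Phi(T,\G) \leq \chi(T) - \tfrac{C}{2} w(T,\G) + O(1).
\end{equation}
Also $\chi(T) \leq h^0(\Lambda_0) + O(1)$, so $\Phi$ is bounded above. Fix a model $(\Lambda,\F)$ at which $\Phi$ is within $1/2$ of its supremum, and write
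$$\chi = \chi(\Lambda), \qquad w = w(\Lambda,\F), \qquad A = \F \cap \Gamma(\Lambda), \qquad \A = \F_\real/A.$$
We allow $\Lambda$ or $\F$ to be zero. This choice is a global relative of the minimization of $p$-adic systems (see \cite{hb}). Here, however, variables may be discarded and new equations may be added.

\begin{lem} \label{extremal} The model $(\Lambda,\F)$ has the following properties.
\begin{enumerate}
\item[(a)] $\chi - w \geq h^0(\Lambda_0) - (C+3)\nu\tau - O(1)$, and $w \leq 3\nu\tau$.
\item[(b)] $\Lambda$ is $2\tau$-dense.
\item[(c)] Every $G \in \Gamma(\Lambda) \setminus \F$ satisfies $\dist(G,\F_\real) \gg e^\tau$.
\item[(d)] Let $T$ be dense, with $\rk T \leq \rk \Lambda$ and an admissible map to $\Lambda$. If $\G$ is a space of forms on $T^{(\tau)}$ containing the pull-back of $\F$, then
$$w(T^{(\tau)},\G) \geq w - \theta (\chi - \chi(T)) - O(1).$$
\end{enumerate}
\end{lem}

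\proof
(a) Let $\G_0$ be the span of the $F_j$ on $\Lambda_0^{(\tau)}$. Choose a $K$-basis among the $F_j$, and apply Hadamard's inequality to the corresponding forms $\omega_i F_j$, whose norms are $\ll B_j$. This gives $w(\Lambda_0^{(\tau)},\G_0) \leq \nu\tau + O(1)$. By Lemma \ref{trunc},
$$\Phi(\Lambda,\F) \geq \Phi(\Lambda_0^{(\tau)},\G_0) - \tfrac12 \geq h^0(\Lambda_0) - (C+3)\nu\tau - O(1).$$
Both claims now follow from (\ref{Phi_up}) and $\chi \leq h^0(\Lambda_0)+O(1)$.

(b) Replace $\Lambda$ by $\Lambda^{(2\tau)}$ and $\F$ by its restriction. By Lemmas \ref{trunc} and \ref{pull}, this increases $\Phi$ by at least $\tau(\rk \Lambda - \rk \Lambda^{(2\tau)}) - O(1)$. Since $\tau$ is large, the two ranks are equal.

(c) Replacing $\F$ by $\F + KG$ increases its dimension by $d$. It increases $w$ by at most $d \log \dist(G,\F_\real) + O(1)$, as one sees by adjoining the forms $\omega_i G$ to $A$. Since $\Phi$ increases by at most $1/2$, the claim follows.

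(d) Let $\G_0 \subseteq \G$ be the pull-back of $\F$. Replacing $\G$ by $\G_0$ if necessary, we may assume that $w(T^{(\tau)},\G) \leq w(T^{(\tau)},\G_0)$. By Lemma \ref{pull}, the number $\gamma = w - w(T^{(\tau)},\G)$ then satisfies
$$\gamma \geq 2\tau(\dim \F - \dim \G_0) - O(1) \geq 2\tau(\dim \F - \dim \G) - O(1).$$
Using Lemma \ref{trunc} and $\rk T \leq \rk \Lambda$, we obtain
\begin{align*}
\tfrac12 &\geq \chi(T^{(\tau)}) - \chi + 3\tau(\rk \Lambda - \rk T^{(\tau)}) + C\big(\gamma - \tau(\dim \F - \dim \G)\big) \\
&\geq \chi(T) - \chi + \tfrac{C}{2} \gamma - O(1).
\end{align*}
This is the assertion, since $C/2 = 1/\theta$.
\endproof

Let $\mu$ be the Haar probability measure on the torus $\A$. It is $e^{-w}$ times Lebesgue measure. By Lemma \ref{rank}(b), $r(\alpha) = r(b_\alpha)$ is well defined for $\alpha \in \A$.

\begin{lem} \label{minor} For every $\rho \geq \tau/5$, we have $\mu \{ \alpha \in \A : r(\alpha) \leq \rho \} \ll e^{\rho/4 - w}$.
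\end{lem}

\proof
The bound is trivial if $\rho \geq 4w$, so by Lemma \ref{extremal}(a) we may assume that $\rho \leq 12\nu\tau$. Choose a maximal $1$-separated subset of $\A$, and assign each point of $\A$ to a nearest point of this subset, its centre. This partitions $\A$ into measurable cells of diameter at most $2$. Nonzero vectors of $A$ have norm at least $e^{2\tau}$, so each cell has measure $\asymp e^{-w}$. The number of cells is $\ll e^{3\nu\tau}$, which is at most $e^{D\theta\rho}$ by (\ref{Dtheta}).

We apply Lemma \ref{counting}. Let $\T$ consist of the dense lattices $T$ with $\rk T \leq \rk \Lambda$, each equipped with an admissible map to $\Lambda$, and let $T_0 = \Lambda$. Put $c(T) = \chi - \chi(T)$. Let $r_T(\alpha)$ be the rank of the pull-back of $b_\alpha$ to $T$. Let $T[\sigma]$ be the kernel of the pull-back of $b_{\sigma'}$, where $\sigma' \in \F_\real$ is a fixed lift of the centre of the cell of $\sigma$. Lemmas \ref{rank}, \ref{kernel} and \ref{halving} give (A1)--(A3) with errors $O(1)$. These errors are less than $E$, because $\rho \geq \tau_0/5$.

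To verify (A4), put $\eta = \rho/D \leq \tau/2$ and $\Gamma = \Gamma(T^{(\tau)})$. Pull-back defines a homomorphism
$$\psi : \A \to \Gamma_\real/\Gamma.$$
Let $X$ be the union of the cells meeting $\{r_T \leq \eta\}$. By Lemma \ref{rank}, every element of $\psi(X)$ has rank at most $\eta + O(1)$. By Lemma \ref{major}, it lies within $O(e^\eta)$ of a point of order $O(e^\eta)$. Since $\rk \Gamma \leq \nu(\nu+1)/2$, we can cover $\psi(X)$ by
$$\ll e^{(2\rk \Gamma+1)\eta} \leq e^{2\nu^2\eta}$$
balls of radius $1/2$. The preimage of each ball is contained in a translate of
$$V = \{\alpha \in \A : \dist(\psi(\alpha),0) \leq 1\}.$$

We now bound $\mu(V)$. Let $\G_0$ be the pull-back of $\F$ to $T^{(\tau)}$, let $A_0 = \G_0 \cap \Gamma$, and let $\Delta = \Gamma/A_0$ with the quotient norm. The map $\psi$ carries $\mu$ to the Haar probability measure on $(\G_0)_\real/A_0$. The unit ball about an element of $\Gamma$ meets $(\G_0)_\real$ only if its image in $\Delta$ has norm at most one. Hence
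$$\mu(V) \ll \covol(A_0)^{-1} e^{h^0(\Delta)}.$$
Let $\G$ be the $K$-span of the preimage of $\Delta^{(0)}$ in $\Gamma$. By Lemma \ref{trunc},
$$w(T^{(\tau)},\G) \leq \log \covol(A_0) - h^0(\Delta) + O(1).$$
Lemma \ref{extremal}(d) therefore gives $\mu(V) \ll e^{\theta c(T) - w}$.

Thus $X$ consists of $\ll e^{\theta c(T) + 2\nu^2\rho/D}$ cells. By (\ref{Dtheta}), and since $\rho$ is large, this proves (A4). So the set $\{r \leq \rho\}$ meets at most $e^{\rho/4}$ cells.
\endproof

Put $P = e^{\tau/4}$, and write $\mathbf e(t) = e^{2\pi i t}$. If $a \in \A$ has finite order $q$, then $q_a(x)$ modulo $\zed$ depends only on $x \in \Lambda/q\Lambda$. Let $g(a)$ be the mean of $\mathbf e(q_a(x))$ over $\Lambda/q\Lambda$. For these Gauss sums we need a bound with no implied constant.

\begin{lem} \label{series} The sum of $|g(a)|$ over all nonzero $a \in \A$ of order at most $P$ is less than $1/4$.
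\end{lem}

\proof
Fix $2 \leq q \leq P$. We apply Lemma \ref{counting} to $\A_q = q^{-1}A/A$, with single points as cells. Let $\T$ be the set of $O_K$-modules $T$ with $q\Lambda \subseteq T \subseteq \Lambda$, and let $T_0 = \Lambda$. By Lemma \ref{extremal}(b) all these lattices are $\tau$-dense. In this proof we use the exact notions
$$c(T) = \log [\Lambda:T], \quad T[a] = \{x \in T : b_a(x,T) \subseteq \zed\}, \quad r_T(a) = \log [T:T[a]].$$
Conditions (A1) and (A2) clearly hold with no error.

For (A3), put $U_0 = T[\sigma]$, $U_1 = T[\beta]$, $U_2 = T[\sigma+\beta]$, and
$$U = \{x \in T : b_\beta(U_0,x) \subseteq \zed\}.$$
The form $b_\beta$ pairs $U_0/(U_0 \cap U_1)$ perfectly with $T/U$, so these groups have the same order $e^\delta$. We have $U_1+U_2 \subseteq U$ and $U_1 \cap U_2 = U_0 \cap U_1$. Therefore
$$r_T(\beta) + r_T(\sigma+\beta) = \log [T:U_1 \cap U_2] + \log [T:U_1+U_2] \geq r_T(\sigma) + 2\delta.$$
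Since $U_0[\beta] \supseteq U_0 \cap U_1$, we have $r_{U_0}(\beta) \leq \delta$, and (A3) follows.

For (A4), consider the $O_K$-module $A_T = \{a \in \A_q : r_T(a) = 0\}$. The map $A_T \times T \to \que/\zed$ given by $(a,x) \mapsto q_a(x)$ is additive in each variable. So
$$T' = \{x \in T : q_a(x) \in \zed \text{ for all } a \in A_T\}$$
has index at most $|A_T|$ in $T$. It contains $q\Lambda$, and it is an $O_K$-module because $q_a(\omega x) = q_{\omega^2 a}(x)$. As $A_T$ is stable under $O_K$, all lifts of its elements lie in $\Gamma(T')$. Hence $w(T',\F) \leq w - \log |A_T|$. Comparing the models $(T',\F)$ and $(\Lambda,\F)$ gives
$$(C-1) \log |A_T| \leq c(T) + \tfrac12.$$
Either $A_T=0$ or $\log|A_T| > 1/2$. In both cases
\begin{equation}
\label{AT}
\log |A_T| \leq \frac{c(T)}{C-2} \leq \theta c(T).
\end{equation}
If $r_T(a) \leq \eta$, then the symmetric pairing $T \times T \to \que/\zed$ induced by $b_a$ has order at most $e^\eta$. The number of such pairings is at most $e^{(\nu(\nu+1)/2+1)\eta} \leq e^{\nu^2\eta}$, and each comes from at most $|A_T|$ elements $a$. With $\eta = \rho/D$, this and (\ref{Dtheta}) prove (A4).

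If $\rho \geq \log q$, then $|\A_q| \leq q^{\nu^2} \leq e^{D\theta\rho}$. So Lemma \ref{counting} gives
$$\#\{a \in \A_q : r_\Lambda(a) \leq \rho\} \leq e^{\rho/4} \qquad (\rho \geq \log q).$$
If $a$ has order exactly $q$, then (\ref{AT}) with $T = \Lambda[a]$ shows that $r_\Lambda(a) \geq \theta^{-1} \log q \geq 100 \log q$. Squaring and differencing gives $|g(a)|^2 \leq e^{-r_\Lambda(a)}$. The elements of order $q$ therefore contribute at most
$$\frac12 \int_{100 \log q}^\infty e^{-\rho/2} e^{\rho/4} \, d\rho = 2q^{-25}.$$
Summing over $q \geq 2$ proves the lemma.
\endproof

\section{Proof of Theorem \ref{warning}}

We apply the circle method to $(\Lambda,\F)$ with a Gaussian weight, as in \cite{goetze}. For $\alpha \in \A$ put
$$S(\alpha) = \sum_{x \in \Lambda} e^{-\pi\tau^2\|x\|^2} \mathbf e(q_\alpha(x)).$$
Since $\F$ is a vector space over $K$, the traces $q_F(x)$, $F \in \F$, all vanish exactly when $x$ is a common zero of $\F$. Hence
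\begin{equation}
\label{orth}
\int_\A S \, d\mu = \sum_{x \in \Lambda,\ \F(x) = 0} e^{-\pi\tau^2\|x\|^2}.
\end{equation}
The major arcs are the sets $\{a+\beta : \beta \in \F_\real,\ \|\beta\| \leq P\}$, where $a \in \A$ has order at most $P$. By Lemmas \ref{pull} and \ref{extremal}(b), nonzero vectors of $A$ have norm at least $e^{4\tau} > 2P^3$. So these balls embed in $\A$ and are disjoint.
\smallskip

{\it Minor arcs.} Suppose that $r(\alpha) \leq \tau/5$, and lift $\alpha$ to $\F_\real$. Lemma \ref{major} gives $t \ll e^{\tau/5}$ and $G \in t^{-1}\Gamma(\Lambda)$ with $\|\alpha - G\| \ll e^{\tau/5}$. Then $\dist(tG,\F_\real) \ll e^{2\tau/5}$, so $G \in \F$ by Lemma \ref{extremal}(c). Thus $\alpha$ lies on a major arc. It follows that $r(\alpha) > \tau/5$ on the complement $\mathfrak m$ of the major arcs.

Expand $|S(\alpha)|^2$ as a sum over pairs $(x+z,x)$, and use
$$\|x+z\|^2 + \|x\|^2 = 2\|x+z/2\|^2 + \|z\|^2/2.$$
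Poisson summation in $x$, followed by (\ref{count}) for the lattice $\Lambda_{b_\alpha}$, gives
$$|S(\alpha)|^2 \leq e^\chi \sum_{z \in \Lambda} \sum_{y \in \Lambda^*} \exp \Big( -\frac{\pi\tau^2\|z\|^2}{2} - \frac{\pi\|b_\alpha z - y\|^2}{2\tau^2} \Big) \ll \tau^{2\nu} e^{2\chi - r(\alpha)}.$$
Split $\mathfrak m$ according to the unit interval containing $r(\alpha)$. By Lemma \ref{minor},
\begin{equation}
\label{minor_int}
\int_{\mathfrak m} |S| \, d\mu \ll \tau^\nu e^{\chi-w} \sum_{j \geq 0} e^{-(\tau/5+j)/4} \ll \tau^\nu e^{\chi - w - \tau/20}.
\end{equation}
\smallskip

{\it Major arcs.} Let $a$ have order $q \leq P$, and let $\|\beta\| \leq P$. In an orthonormal basis, let $\xi_j$ be the eigenvalues of $b_\beta$, and put $M = \tau^2 I - i b_\beta$. For $x_0 \in \Lambda$, Poisson summation gives
$$\sum_{x \in x_0 + q\Lambda} e^{-\pi x^t M x} = q^{-\rk \Lambda} e^\chi J(\beta) \sum_{y \in q^{-1}\Lambda^*} \mathbf e(y(x_0))\, e^{-\pi y^t M^{-1} y},$$
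where $J(\beta) = \prod_j (\tau^2 - i\xi_j)^{-1/2}$ with principal square roots. The real part of $M^{-1}$ has eigenvalues $\tau^2/(\tau^4+\xi_j^2) \geq P^{-2}$, and nonzero $y$ have norm at least $e^{2\tau}/P$. So the last sum is $1 + O(\exp(-e^\tau))$, and
$$S(a+\beta) = e^\chi J(\beta) \big( g(a) + O(\exp(-e^\tau)) \big).$$

At this point we use that $K$ has no real place. Multiplication by $(i,\dots,i) \in K_\real$ is an isometry that takes $b_\beta$ to $-b_\beta$. The eigenvalues $\xi_j$ are therefore symmetric about zero, and
$$J(\beta) = \prod_j (\tau^4 + \xi_j^2)^{-1/4} > 0.$$
In particular, the integral of $J$ over $\|\beta\| \leq P$ is at least its integral over $\|\beta\| \leq 1$, which is $\gg \tau^{-\nu}$. There are at most $P^{\nu^2}$ major arcs, and $g(0)=1$. By Lemma \ref{series}, the real part of the integral of $S$ over the major arcs is $\gg \tau^{-\nu} e^{\chi-w}$.
\smallskip

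Together with (\ref{minor_int}), this shows that (\ref{orth}) is $\gg \tau^{-\nu} e^{\chi-w}$. By (\ref{count}), the vectors of norm greater than one contribute $\ll e^{\chi-\tau^2}$. This is negligible, since $w \leq 3\nu\tau$. Hence $\F$ has $\gg \tau^{-\nu} e^{\chi-w}$ common zeros in the unit ball of $\Lambda$.

The admissible map $\Lambda \to \Lambda_0$ takes them, with fibres of bounded size, to common zeros of $F_1,\dots,F_R$ in the unit ball of $\Lambda_0$. By Lemma \ref{extremal}(a) and (\ref{tau}), the number of these is
$$\gg e^{h^0(\Lambda_0) - (C+4)\nu\tau} \gg e^{h^0(\Lambda_0)} (B_1 \cdots B_R)^{-d\kappa(n)}.$$
In view of (\ref{count}), Theorem \ref{warning} is proved. \qed

\section{Small zeros and totally isotropic subspaces}

In this section dimensions are over $K$, and implied constants depend on $K$ and $N$. Let $\|\ \|$ be the standard Euclidean norm on $K_\real^N = \cee^{dN/2}$. Then $H(x) \leq \|x\|$ for $0 \neq x \in O_K^N$. Conversely, by finiteness of the class group and Dirichlet's unit theorem, every nonzero vector over $K$ has a nonzero multiple with integral coordinates and norm $\ll H(x)$.
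\smallskip

\noindent
{\it Proof of Theorems \ref{siegel} and \ref{subspace}.} Scale each $F_j$ so that its coefficients are integral and of size $\ll H(F_j)$. Put $\HH = \prod_j H(F_j)$ and
$$X_i = c \big( H(Z) \HH^{\kappa+i-1} \big)^{1/L'} \qquad (1 \leq i \leq m),$$
where $c$ is large in terms of $K$ and $N$. We construct linearly independent $x_1,\dots,x_m \in Z \cap O_K^N$ with $\|x_i\| \leq X_i$, such that every $F_j$ vanishes on their span.

Suppose that $x_1,\dots,x_{i-1}$ have been found. Choose $i-1$ coordinate functions that are independent on their span. Let $\Lambda_i$ be the common kernel, in $Z \cap O_K^N$, of these coordinates and of the linear forms
$$x \mapsto F_j(x_l+x) - F_j(x_l) - F_j(x) \qquad (j \leq R,\ l<i).$$
The lattice $Z \cap O_K^N$ has covolume $\asymp H(Z)^d$ (see \cite{schmidt_heights}), so it has $\gg X_i^{dL} H(Z)^{-d}$ points of norm at most $X_i/2$. On these points our linear forms take $\ll (\HH X_i^{2R+1})^{d(i-1)}$ tuples of values. By the box principle,
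$$\#\{x \in \Lambda_i : \|x\| \leq X_i\} \gg \left( \frac{X_i^{L-(i-1)(2R+1)}}{H(Z) \HH^{i-1}} \right)^d.$$
Apply Theorem \ref{warning} to $\Lambda_i$, with $n=L$, the norm $\|x\|/X_i$, and $B_j \asymp H(F_j) X_i^2$. The number of common zeros in this ball is
$$\gg \left( \frac{X_i^{L'}}{H(Z) \HH^{\kappa+i-1}} \right)^d = c^{dL'}.$$
For large $c$ there is a nonzero one, which we take as $x_i$. It is orthogonal to the previous vectors for every $F_j$, and it lies outside their span by the choice of coordinates.

The span $W$ of $x_1,\dots,x_m$ has $H(W) \leq \prod_i H(x_i) \leq X_1 \cdots X_m$, which is the required bound. \qed
\smallskip

If $F$ is a single regular form on $K^N$, we can choose $m$ standard basis vectors that pair perfectly with $W$ under $F$. Together with $W$ they span an orthogonal sum of $m$ hyperbolic planes, and this sum has height at most $H(W)$. Thus Theorem \ref{subspace} also bounds the height of a hyperbolic summand of dimension $2m$ in a Witt decomposition.
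\smallskip

\noindent
{\it Proof of Corollary \ref{exponent}.} The upper bound is Theorem \ref{subspace} with $Z=K^N$. For the lower bound, consider all quadratic forms with coefficients in $O_K$ of size at most $B$. Vanishing on a given $m$-dimensional subspace $W$ imposes $m(m+1)/2$ independent linear conditions over $K$, so it determines that many coefficients in terms of the others. The proportion of $R$-tuples that vanish on $W$ is therefore $\ll B^{-dRm(m+1)/2}$, uniformly in $W$.

By a theorem of Schmidt \cite{schmidt_heights}, the number of $m$-dimensional subspaces of $K^N$ of height at most $X$ is $\ll X^{dN}$. Hence, if $c>0$ is small and $B$ is large, some $R$-tuple of nonzero forms vanishes on no such subspace of height at most $cB^{Rm(m+1)/2N}$. This proves the lower bound. The asymptotic statements follow from $\kappa(N) \ll (\log dN)^2$. \qed
\smallskip

Since Theorem \ref{warning} is uniform in the coefficients, it also applies to Diophantine inequalities.

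\begin{cor} Let $F_1,\dots,F_R$ be complex quadratic forms in $N$ variables whose coefficients have modulus at most one. Let $\kappa = \kappa(N)$ with $d=2$. For every $X \geq 1$ there is $0 \neq x \in \zed[i]^N$ with $\|x\| \leq X$ and
$$\max_j |F_j(x)| \ll_{N,R} X^{4 - \frac{N}{\kappa R}}.$$
\end{cor}

\proof
Put $B = cX^{N/(\kappa R) - 2}$, with $c>0$ small. If $B<1$, take a standard basis vector. Otherwise round the coefficients of $BF_j$ to Gaussian integers, obtaining forms $G_j$. By Theorem \ref{warning} they have $\gg X^{2N}(BX^2)^{-2\kappa R} = c^{-2\kappa R}$ common zeros of norm at most $X$. At a nonzero one, $|F_j(x)| \ll X^2/B$.
\endproof

Finally, the hypothesis on $K$ is necessary. Suppose that $K$ has a real place $v$, and let $N \geq 5$. Choose totally positive $a \in O_K$ that are arbitrarily large at $v$ and bounded at the other infinite places. The form
$$F = X_1^2 + \dots + X_{N-1}^2 - aX_N^2$$
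is isotropic by the Hasse--Minkowski theorem. If $a_v$ denotes the image of $a$ at $v$, then $H(F) \asymp a_v^{1/d}$. Every nontrivial zero can be scaled so that $x_N=1$. All its local heights are then at least one, and the local height at $v$ is at least $a_v^{1/2d}$. Thus $H(x) \gg H(F)^{1/2}$, however large $N$ is.

\end{document}
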